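# Relative Reshetikhin–Turaev invariants of fibered links and the Volume Conjecture for their Dehn fillings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Turaev–Viro invariants of every sufficiently long Dehn filling of every hyperbolic fibered link grow at the rate of the hyperbolic volume, as conjectured by Chen and Yang. This covers all but finitely many Dehn surgeries on each hyperbolic fibered knot. More generally, we prove the volume part of Wong and Yang's conjecture for the relative Reshetikhin–Turaev invariants of these fillings: for all cone angles up to $2\pi$ when the slopes are long, and for small cone angles when they are arbitrary. The main new tool is an exact comparison of a state sum at two different levels.

## 1. Introduction

Wong and Yang [WY] proposed to reach the Volume Conjecture for closed 3-manifolds by starting from a cusped manifold and increasing the cone angles from $0$ to $2\pi$. So far this has been done for families whose invariants have an explicit formula with a tractable saddle point. We carry it out for the long fillings of an arbitrary hyperbolic fibered link.

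### 1.1 Volume Conjecture for Dehn fillings of fibered links

All invariants are taken in the $SO(3)$ theory at $q=e^{2\pi i/r}$, with $r$ odd. Let $L$ be a framed link in a closed oriented 3-manifold $M$, with even colors $\mathbf m^{(r)}$, and let
$$\theta_i=\Big|2\pi-\lim_{r\to\infty}\frac{4\pi m_i^{(r)}}r\Big|.$$
Conjecture 1.1 of [WY] predicts that $\frac{4\pi}r\log \mathrm{RT}_r(M,L,\mathbf m^{(r)})$ tends to the complex volume of the cone manifold $M_{L_{\boldsymbol\theta}}$.

Let $X$ be the complement of a hyperbolic fibered link in any closed oriented 3-manifold. Write $|s|$ for the length of a slope on a fixed cusp section.

**Theorem 1.1.** *There is $\epsilon=\epsilon(X)>0$ with the following property. Let $M$ be the filling of $X$ along any slopes $s_i$, and let $L$ consist of the cores. If $\theta_i\le\epsilon|s_i|$ for all $i$, then*
$$\lim_{r\to\infty}\frac{4\pi}r\log\big|\mathrm{RT}_r(M,L,\mathbf m^{(r)})\big|=\mathrm{Vol}(M_{L_{\boldsymbol\theta}}),$$
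*where the cone metric is the one given by Thurston's deformation of the complete structure.*

For $|s_i|\ge2\pi/\epsilon$ all cone angles are allowed. This gives the conjecture of Chen and Yang [CY] in the following cases.

**Theorem 1.2.** *Let $M$ be obtained by filling any set of cusps of $X$ along slopes of length at least $2\pi/\epsilon$. Then*
$$\lim_{r\to\infty}\frac{2\pi}r\log \mathrm{TV}_r(M)=\mathrm{Vol}(M).$$
*In particular, this holds for all but finitely many Dehn surgeries on each hyperbolic fibered knot.*

Every closed oriented 3-manifold contains a hyperbolic fibered knot [So], so Theorem 1.1 applies in every such manifold. We do not obtain the Chern–Simons term, and $\epsilon$ is not effective.

### 1.2 Relationship with earlier work

For closed manifolds, the conjecture was known for fillings of the figure-eight knot [O, WY2] and for long fillings of twist knots [CZ, GMWY]. Shen [Sh] and Meng, Wu, Yang and Yang [MWYY] recently proved it for long integral fillings of fundamental shadow links, after the small-angle results of [WY, PW]. In those cases the phase is also known. Both [Sh] and [MWYY] rest on an approximate reflection symmetry of the $6j$-symbol. The evenness in Proposition 6.4 plays that role here.

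Several of our ingredients are borrowed:

- Baxter operators come from [Ka, SS].
- Section 2.4 is a quantitative form of Gromov and Thurston's smearing argument [Th].
- The integral in Section 5 is the Ponsot–Teschner symbol, whose geometry was studied in [LMSWY].
- The pairing in Section 5 is modeled on the period relations for $q$-hypergeometric integrals [TaV].
- The comparison of two levels by a quantum dilogarithm is in the spirit of quantum modularity [GZ].

### 1.3 Outline of the proof

The invariants of $X$ are traces of the monodromy. We study these traces with skeins inserted.

In Section 3 we express a state sum at level $r+8$ through sums at level $r$. In Section 4 we use this to bound long products of the monodromy and of curve operators. The bound shows that only the hyperbolic structure can contribute at the rate $\mathrm{Vol}(X)$. In Section 5 we show that some inserted skein attains this rate. In Section 6 we remove the insertion, derive a first order difference equation in the colors, and perform the filling.

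## 2. Preliminaries

Throughout, $N=r/2$, $A=e^{\pi i/r}$, $q=A^2$, $\zeta=q^2$ and $[x]=\sin(\pi x/N)/\sin(\pi/N)$. The function $D$ is the Bloch–Wigner dilogarithm, and $v_3=\max D$. Constants $C,c>0$ are independent of $r$, which is large.

### 2.1 Quantum representations

Write $X$ as the mapping torus of $f:\Sigma\to\Sigma$, where $f$ fixes $\partial\Sigma=\partial_1\cup\dots\cup\partial_\nu$ pointwise. Put $V=\mathrm{Vol}(X)$. We label an even color by the odd integer $n=\text{color}+1$.

For $n=(n_1,\dots,n_\nu)$, the TQFT [BHMV] gives a module $V_n$ of dimension $r^{O(1)}$ over the Kauffman bracket skein algebra $\mathcal S$ of $\Sigma$. The curve $\partial_i$ acts on it by $-q^{n_i}-q^{-n_i}$. There is also an operator $B$ with $BaB^{-1}=f(a)$. For an indefinite Hermitian form, $B$ is unitary and curves are self-adjoint. The curves of a pants decomposition have simple joint spectrum. Put
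$$\mathrm{Tr}_n(a)=e^{-NV/2\pi}\,\mathrm{tr}(Ba|V_n),\qquad J(n)=\mathrm{Tr}_n(1).$$
Then
$$\mathrm{Tr}_n(aw)=\mathrm{Tr}_n(wf(a)).\tag{2.1}$$

Up to a common factor of modulus $r^{O(1)}$, the numbers $\mathrm{tr}(B|V_n)$ are the relative invariants of the filling along $\partial\Sigma$. Other fillings are obtained by applying the $SL_2(\mathbb Z)$ representation of the torus. The Turaev–Viro invariant of a link complement is a constant times $\sum_{\mathbf m}|\mathrm{RT}_r|^2$ [DKY, BDKY].

View $\Sigma$ as a disk with bands, and filter $\mathcal S$ by the number of passages over the bands. Let $t_1,\dots,t_p$ be the simple closed curves that pass over each band at most once. At $A=1$, the trace identities show that the ordered monomials in the $t_i$ of degree at most $d$ span the $d$-th filtered piece. This piece is free of finite rank, so they still span near $A=1$, with coefficients regular at $A=1$. Commutators are divisible by $A-1$.

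**Lemma 2.1.** *Fix a finite ordered alphabet of letters $t_i-\mathrm{const}$ containing all the $t_i$. Let $\varpi>0$ be a function of the letter counts of a word that changes by at most a fixed factor when a letter is added or removed. There is $\delta>0$ such that, for every linear functional $T$, the bound $|T(w)|\le\varpi(w)$ for ordered words of degree at most $\delta r$ implies $|T(w)|\le2^{\deg w}\varpi(w)$ for all words of degree at most $\delta r$.*

*Proof.* Let $M$ be the maximum of $|T(w)|\varpi(w)^{-1}e^{-a\,\mathrm{inv}(w)/r}$, where $\mathrm{inv}$ counts inversions. Suppose a maximizer is not ordered, and swap an adjacent inverted pair. The error is $O(1/r)$ times boundedly many words of no larger degree, each with at most $\mathrm{inv}(w)+C\delta r$ inversions. So
$$M\le\big(e^{-a/r}+C'e^{aC\delta}/r\big)M.$$
For $a=4C'$ and small $\delta$ this forces $M=0$. Hence $M\le1$. Finally $\mathrm{inv}(w)\le\delta r\deg w$. ∎

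Taking $\varpi=1$ and dualizing, such a word is a combination of ordered monomials whose coefficients have total modulus at most $2^{\deg w}$.

### 2.2 Quantum tori and Baxter operators

Mark enough points on $\partial\Sigma$ that there is a triangulation $\Delta$ without loop arcs, and that the co-core of each band joins distinct marked points. Let $\mathcal A\supset\mathcal S$ be the part of Muller's skein algebra with an even number of ends at each marked point.

Each triangulation embeds $\mathcal A$ in a quantum torus $x^ux^v=A^{\omega(u,v)/2}x^{u+v}$, and the monomials with nonnegative exponents lie in $\mathcal A$ [Mu]. On our exponents $\omega$ is even. Its kernel is spanned by the products of the boundary arcs of each component [LP]. We set these products to $1$, which loses nothing on elements with prescribed numbers of ends. Let $\mathbb L$ be the resulting lattice and $d$ its rank.

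Let $\Phi$ be a formal symbol with $\Phi(Z)=(1-Z)\Phi(\zeta Z)$. After a linear identification of the lattices, a flip changes the embedding by conjugation with $\Phi(Z)$, where $Z=-A^{\pm2}x^v$ and $\omega(v,\mathbb L)\subset4\mathbb Z$ [FG]. At $A=1$, a point of the torus gives a $PSL_2(\mathbb C)$ local system with flags at the marked points. A curve is then $\pm$ its trace, and $Z$ is the cross-ratio of the flipped quadrilateral.

Each $t=t_i$ is the core of an annulus with one marked point on each side. In a triangulation containing this annulus,
$$t=Y+Y^{-1}+U,\qquad YU=\zeta UY,$$
where $Y,U$ are monomials and $U/Y$ is the monomial of a flip. Put $\mathbf Q(c)=\Phi(cY)\Phi(cU)\Phi(c/Y)$.

Conjugation by $\Phi(cU)$ sends $Y^{-1}$ to $Y^{-1}(1-cU)^{-1}$. Conjugation by $\Phi(cY)$ sends $U$ to $U(1-cY)^{-1}$. Hence
$$\mathbf Q(c)\mathbf Q(\zeta c)^{-1}=(1-cY)-cU-cY^{-1}(1-cY)=1-ct+c^2.$$
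With $p_j(t)=1-c\zeta^jt+c^2\zeta^{2j}$ we get
$$F_{m,k}:=\prod_{0\le j<k}p_{m+j}(t)=\mathbf Q(c\zeta^m)\,\mathbf Q(c\zeta^{m+k})^{-1}.\tag{2.2}$$

Classically, the three factors of $\mathbf Q(c)$ have arguments $z_1=cY$, $z_2=cU/(1-z_1)$ and $z_3=c/Y'$, where $Y'=Y(1-z_2)$. We have $\prod(1-z_j)=1-ct+c^2$. The induced map fixes $t$ and all arcs outside the annulus, so it is a twist along $t$. Write $t=\eta+\eta^{-1}$ and $\Gamma(Y)=D(\eta Y)+D(Y/\eta)$. Then
$$\sum_jD(z_j)=D(c\eta)+D(c/\eta)+\Gamma(Y)-\Gamma(Y').\tag{2.3}$$
Indeed, we have
$$U=-\frac{(1-\eta Y)(1-Y/\eta)}Y,\qquad 1-\eta^{\pm1}Y'=\frac{(1-c\eta^{\pm1})(1-\eta^{\pm1}Y)}{1-cY}.$$
These show that the two sides of (2.3) have the same $\sum z\wedge(1-z)$, and both sides vanish at $c=0$.

The number $\Gamma(Y)$ is the volume of the cone from the two triangles of the annulus to a fixed point of the holonomy of $t$. The orientation is the one for which a flip in the annulus has $D(Z)=\Gamma(\text{before})-\Gamma(\text{after})$.

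### 2.3 Quantum dilogarithm and double sine functions

Let $\varphi_N$ be Faddeev's function, normalized by $\varphi_N\to1$ as $\operatorname{Im}x\to+\infty$ and
$$\varphi_N(x+1)=\frac{\varphi_N(x)}{1-e^{2\pi ix/N}},\qquad\varphi_N(x+N)=\frac{\varphi_N(x)}{1-e^{2\pi ix}}.$$
Up to sign, $\log\varphi_N(x)$ is $\int_{\mathbb R+i0}\frac{e^{xy}\,dy}{y(1-e^y)(1-e^{Ny})}$. We have $\overline{\varphi_N(x)}\,\varphi_N(N+1-\bar x)=1$.

The double sine function $S$ differs from $1/\varphi_N$ by a Gaussian and satisfies $S(x+1)=2\sin(\pi x/N)S(x)$. For $\frac12\le\operatorname{Re}x\le N$,
$$\log|S(x)|=-\frac N\pi\operatorname{Re}\Lambda\Big(\frac{\pi x}N\Big)+O\Big(\log N+\frac{|\operatorname{Im}x|}N\Big),\tag{2.4}$$
where $\Lambda$ is the analytically continued Lobachevsky function.

Let $\mathbf T$ be the quantum torus modulo the relations that the $r$-th powers of a basis of monomials are $1$. It is a $C^*$-algebra of dimension $r^d$. For $\xi\in\mathbb C^d$, put $\pi_\xi(x^u)=e^{\langle\xi,u\rangle/r}x^u\in\mathbf T$.

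If $Z=\pi_\xi(cx^v)$, then $Z^r$ is a scalar $e^{4\pi i\sigma}$, and the spectrum of $Z$ lies in $\zeta^{\sigma+\mathbb Z}$. Assume $Z^r\ne1$ and put $e^\beta=1-Z^r$. The function
$$w(\zeta^{\sigma+a})=e^{\beta a/r}\varphi_N(\sigma+a)$$
is $r$-periodic in $a$. We call $w(Z)^{\pm1}$ a *layer*. The functional equation gives
$$\pi_\xi(\Phi a\Phi^{-1})=w(Z)\,\pi_{\xi'}(a)\,w(Z)^{-1},$$
where $\xi'$ depends only on $\xi$, $v$ and $\beta$. Replacing $\sigma$ by $\sigma+1$ divides the layer by $1-Z$. So (2.2) holds exactly with layers in place of $\Phi$.

### 2.4 Volumes of surface group representations

Let $\rho:\pi_1\Sigma\to PSL_2(\mathbb C)$. Label the lifts of the marked points equivariantly by probability measures on $\mathbb{CP}^1$, for instance by flags. Extend $D$ of the cross-ratio multilinearly, and let $\mathrm{vol}_k(\rho)$ be its sum over a sequence of flips from $\Delta$ to $f^k(\Delta)$. Changing the labels changes $\mathrm{vol}_k$ by the volumes of two prisms, hence by a bounded amount.

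Orient $X$ so that the flips represent its fundamental class. Let $\rho_0$ be the restriction of its holonomy to $\pi_1\Sigma$.

**Proposition 2.2.** *There is $C_1$, and for each neighborhood $\mathcal U$ of the character of $\rho_0$ there are $T,\eta>0$, such that for all $\rho$ and $k$*
$$\mathrm{vol}_k(\rho)\le kV+C_1-\eta\,\#\{T\le j\le k-T:\rho\circ f_*^j\notin\mathcal U\}.$$

*Proof.* The action of $\pi=\pi_1\Sigma$ on $S^2=\partial\mathbb H^3$ is amenable, so there is a measurable $\rho$-equivariant map $\phi:S^2\to\mathrm{Prob}(\mathbb{CP}^1)$. Send each cusp point to a fixed point of the image of its stabilizer in $\pi$. Pulling back $D$ gives a $\pi$-invariant cocycle $\mathbf c$ with $|\mathbf c|\le v_3$.

This cocycle defines a bounded closed 3-form on the convex set of probability measures, whose integral over an affine simplex is $\mathbf c$. Two Lipschitz maps of $\mathbb H^3$ into this set give pull-backs that differ by $d\alpha$, where $\alpha$ is bounded and comes from the linear homotopy. One such map is the visual measure; call its pull-back $\Omega$. Any cusped manifold gives another, with values in the measures on its cusp points and constant on horoballs. Its pull-back integrates to the value of $\mathbf c$ on an ideal fundamental cycle.

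Let $w$ be a cutoff on $\pi\backslash\mathbb H^3$ that equals $1$ on $k$ periods and has $\int|dw|=O(1)$. Stokes' theorem for $X$ gives $\int w\Omega=\mathrm{vol}_k(\rho)+O(1)$. The cusps contribute nothing, since $\alpha$ is bounded.

Now apply Stokes' theorem to the translate by $g$ of the figure-eight knot group, and integrate over $g\in\pi\backslash PSL_2(\mathbb C)$. The error is again $O(\int|dw|)$. With $\Delta_0$ a regular ideal tetrahedron and $o$ a base point,
$$\mathrm{vol}_k(\rho)=kV-\frac1{v_3}\int w(go)\big(v_3-\mathbf c(g\Delta_0)\big)\,dg+O(1).$$
The integrand is nonnegative. It therefore suffices to show that $\rho_i\to\rho_0$, up to conjugacy, whenever $\mathbf c_i(g\Delta_0)\to v_3$ locally in measure.

Let $\psi_i(z)$ be a random point with law $\phi_i(z)$. Below, all statements hold in measure and $\psi=\psi_i$. Most regular tetrahedra are sent to almost regular ones. Move two typical points and their images to $\infty$ and $0$. Then $\psi$ almost preserves equilateral triangles in $\mathbb C$. Reflecting triangles gives $\psi(az)=(a+o(1))\psi(z)$ for each nonzero Eisenstein integer $a$, and then
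$$\psi(z+z')=\psi(z)+\psi(z')+o(|\psi(z)|+|\psi(z')|).$$

Scale $\psi$ so that the median of $|\psi|$ on the unit disk is $1$, and let $E$ be the half of the disk where $|\psi|\le1$. For $|z|\le1/10$, two of the sets $E+jz$ with $0\le j\le9$ overlap in a definite measure. Hence $|\psi(z)|\le3$, and by scaling $|\psi(z)|\le C|z|$ everywhere.

So the $\psi_i$ subconverge to a nonzero additive Lipschitz map commuting with $e^{\pi i/3}$, which is complex linear. Equivariance now gives $\rho_i\to\rho_0$. ∎

## 3. Comparison of two levels

Put $N'=N+4$, which corresponds to the level $r+8$. For $z=e^{2\pi iu}$ put
$$e_\infty(u)=\exp\Big(\frac{\mathrm{Li}_2(z)}{2\pi i}+u\log(1-z)\Big).$$
Then $e_\infty(u+1)=(1-z)e_\infty(u)$, and
$$\log|e_\infty(u)|=\frac{D(z)}{2\pi}+\operatorname{Re}u\,\log|1-z|.\tag{3.1}$$

**Lemma 3.1.** *There are entire functions $g_N^\pm$ with*
$$\varphi_{N'}(x)^{\pm1}=\sum_{n\in\mathbb Z}g_N^\pm\Big(\frac{x-nN'}N\Big)\varphi_N(x-4n)^{\pm1}.$$
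*They have Gaussian decay in every horizontal strip, uniformly in $N$. They converge to $\chi^\pm e_\infty^{\pm4}$, where $\sum_n\chi^\pm(u-n)=1$.*

*Proof.* Let $e=\varphi_{N'}/\varphi_N$. The functional equations give
$$\varphi_{N'}(x)=e(x-nN')\,\varphi_N(x-4n)\quad\text{for all }n.$$
The integral formula shows that $e$ is holomorphic and nonzero for $|\operatorname{Re}x|<N$, and that $e(Nu)\to e_\infty(u)^4$.

By the displayed identity, $e$ has $O(n)$ poles near $-nN'$ for each $n\ge1$, and no others. If $x$ is a pole, then so is $x-N'$, with at least the same order. Also $|e(Nu)|\le C_L^{1+|u|}$ on the lines $\operatorname{Im}u=\pm L$.

Taking a product over the poles $\mathsf p$ with multiplicity, put
$$H(x)=\frac1{\sqrt\pi}\int_{-\infty}^{x/N}e^{-y^2}dy\ \prod_{\mathsf p}\big(1-e^{-(x-\mathsf p)^2/N^2}\big).$$
In strips, $H$ tends to $0$ on the left and to $1$ on the right, at a Gaussian rate. So $\chi(x)=H(x)-H(x-N')$ is a partition of unity, and $\chi e$ is entire. Take $g_N^+(u)=(\chi e)(Nu)$. The bound on the two lines extends to the strip between them by Phragmén–Lindelöf. For $g_N^-$, exchange left and right. ∎

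Consider a summand
$$f_N(a)=(-1)^{\mathbf e\cdot a}\,\zeta^{Q(a)+\lambda\cdot a}\prod_i\varphi_N(a_i+\sigma_i)^{\pm1},\qquad a\in\mathbb Z^{\mathsf d}.$$
Here $\mathbf e$ is an integer vector, $Q$ is a quadratic form with values in $\frac14\mathbb Z$, and the product is over some of the coordinates. Assume that $f_N$ is $2N$-periodic and $f_{N'}$ is $2N'$-periodic. Assume also that $\lambda/N$ and $\sigma/N$ converge and that $\operatorname{Im}\lambda$ is bounded.

Let $K_N(\nu,\nu')$ be the sum over a period of $\zeta^{\nu'\cdot a}f_N(a)$, with $\sigma$ replaced by $\sigma-4\nu$.

**Proposition 3.2.** *We have*
$$K_{N'}(0,0)=\sum_{\nu,\nu'}T_N(\nu,\nu')\,K_N(\nu,\nu'),$$
*where the $T_N$ converge, and $\sum|T_N|e^{L(|\nu|+|\nu'|)}$ is bounded for every $L$.*

*Suppose $u$ solves the limiting equations $f_N(a+4e_j)/f_N(a)\to1$ at $a=Nu$, and that the numbers $z_i=\lim e^{2\pi i(u_i+\sigma_i/N)}$ differ from $1$. In the limit of the series, substitute $e^{2\pi i\nu'\cdot u}\prod(1-z_i)^{\pm4\nu_i}$ for $K_N(\nu,\nu')$. The result has modulus $e^{4\mathsf v}$, where*
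$$\mathsf v=\sum_i\pm\Big(\frac{D(z_i)}{2\pi}+\lim\frac{\operatorname{Re}\sigma_i}N\log|1-z_i|\Big)+2\pi\lim\frac\lambda N\cdot\operatorname{Im}u.\tag{3.2}$$

*Proof.* Let $\varrho$ be the indicator of the unit cube convolved with a Gaussian. Insert $1=\sum_n\varrho(a/N'-n)$ into $K_{N'}$, and apply Lemma 3.1 to each factor. With $\tilde Q(a)=Q(a)+\lambda\cdot a$,
$$\frac{\tilde Q(a)}{N'}-\frac{\tilde Q(a-4n)}N=-\frac{4\tilde Q(a-nN')}{NN'}+4Q(n),$$
and $4Q(n)$ is an integer. Substituting $a\to a+4n$ therefore gives
$$K_{N'}=\sum_\nu\ \sum_{a\bmod r}f_N^{(\nu)}(a)\sum_ng_\nu(a/N-n).$$
Here $f_N^{(\nu)}$ has $\sigma$ replaced by $\sigma-4\nu$. The function $g_\nu$ is entire, with Gaussian decay in $(u,\nu)$ in strips. Let $T_N(\nu,\cdot)$ be the Fourier coefficients of the periodic function $\sum_ng_\nu(u-n)$. Their decay follows by shifting contours.

After the substitution, the partitions $\chi^\pm$ sum to $1$. The series becomes $\sum_n\varrho(u-n)E(u-n)^4$, where
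$$E(u)=e^{-2\pi i(Q(u)+\lambda\cdot u/N)}\prod_ie_\infty(u_i+\sigma_i/N)^{\pm1}.$$
The equations say that $E(u-n)^4=E(u)^4$, so the sum is $E(u)^4$. Formula (3.2) follows from (3.1), because the moduli of the same equations cancel the terms containing $\operatorname{Re}u$. ∎

## 4. An upper bound with insertions

Let $\mathcal G$ be the finite set of characters of $\mathcal S|_{A=1}$ lying over $\rho_0$. The goal of this section is the following.

**Proposition 4.1.** *Suppose $\prod_a(t_{i_a}-\gamma_a)$ vanishes on $\mathcal G$. There is $C$, and for every $\varepsilon>0$ there is $\delta>0$, such that*
$$\Big|\mathrm{Tr}_n\Big(\prod_a(t_{i_a}-\gamma_a)^{k_a}\,w\Big)\Big|\le e^{o(r)}\,\varepsilon^{\min k_a}\,C^{\sum k_a+\deg w}$$
*uniformly in $n$, for all words $w$ in the $t_i$ with $\sum k_a+\deg w\le\delta r$. In particular $|J(n)|\le e^{o(r)}$.*

### 4.1 A weighted product of layers

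We choose constants in the order $\ell,R,\Theta,\ell',\varsigma,\delta,K,\tau_0$. The constants $\varsigma,\delta,\tau_0$ are small and the others are large.

A *block* is the sequence of flips realizing $f^\ell$. A *junction* is a product of factors $F_{m,k}$ as in (2.2), in the following order:

- one *marked* factor for each $a$, with curve $t_{i_a}$ and parameter $c_0$ satisfying $|c_0|<1$ and $|c_0+c_0^{-1}-\gamma_a|<\varsigma$;
- one unmarked factor for each $t_i$, with $c_0=1/2$.

Each factor consists of six layers, together with flips to and from its annulus.

Take $K$ blocks, each followed by a junction, and divide them into *groups* of $\ell'$. At each end add $d$ layers with arguments $\varepsilon_jx^{v_j}$, where the $\varepsilon_j$ are small and the $v_j$ form a basis of $2\mathbb L$. For generic $\xi$ this defines an element of $\mathbf T$.

Fix $r_0$. We use the levels $r\equiv r_0\pmod 8$ with $\tau=r/r_0\in[\tau_0,1]$. At level $r$, replace $c_0$ by $c=c_0^{1/\tau}$ and $\varepsilon_j$ by $\varepsilon_j^{1/\tau}$. Then the numbers $\sigma,\beta$ of all the layers do not depend on $r$.

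Let $\mathbf K_r(k,m,b)$ be the coefficient of $x^b$. Here each factor $\alpha$ has its own $k_\alpha\in\mathbb Z_{\ge0}$ and $m_\alpha\in\frac12\mathbb Z$. Expand each layer in powers of its argument, and write the coefficient extraction as a Fourier sum. This shows that $\mathbf K_r$ is a sum of the kind treated in Proposition 3.2.

With $R_\alpha\in[R,R+1]$, define the convex weight
$$H=\sum_\alpha\Big(\frac{R_\alpha k_\alpha}{\sqrt\tau}+|m_\alpha|\Big)-\ell'\Theta\sum_{\text{groups}}\min\Big(\frac{\delta r_0(\tau-1+\varsigma)_+}\varsigma,\ \min_{\alpha\text{ marked}}k_\alpha\Big).$$
Put $Z_r=\sup|\mathbf K_r|e^{-H}$.

**Proposition 4.2.** *For generic $\varepsilon_j$ and $R_\alpha$,*
$$\log Z_{r_0}\le\frac{r_0}{4\pi}(K\ell V+C)+o(r_0),$$
*where $C$ does not depend on $K$.*

The size of the layers gives $|\log Z_r|\le C_Kr$, with $C_K$ independent of $\tau_0$. It also shows that $k,m=O(r)$ at all near-maximizers.

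### 4.2 Limit points

Take parameters at which $|\mathbf K_r|e^{-H}$ is within a bounded factor of its supremum. Pass to a subsequence and move the parameters by a bounded amount. We may then assume that each nonnegative coordinate is $0$ or tends to infinity, that $\tau$ and $\mu_\alpha=k_\alpha/N$ converge, and that the normalized translates of $\mathbf K_r$ converge to a nonzero function on a lattice orthant.

The translations generate a commutative weighted $\ell^1$ algebra acting on this function. The weight is the exponential of the directional derivative of $H$. A *limit point* is a character of the quotient of this algebra by the annihilator of the function. Limit points exist, and they have three properties.

1. They satisfy the limit of every exact linear relation of bounded length.
2. The logarithms of the moduli of their values on translations form a subgradient of $H$, one-sided at vanishing coordinates.
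3. Left and right multiplications by monomials are translations of $b$ times phases. Since $H$ does not involve $b$, they define points $x_-,x_+$ of the unit torus.

Let $u_\alpha$ be the value on $k_\alpha\to k_\alpha+1$. It is the value of $p_{m+k}(t)$. Property 2 gives $|u_\alpha|\le e^{R_\alpha/\sqrt\tau}$ always, and $|u_\alpha|\ge e^{-\ell'\Theta}$ when $k_\alpha\to\infty$.

Call a group *active* if all its marked $\mu_\alpha$ are positive and $\tau>1-\varsigma$. Property 2 also gives the following.

$(*)$ If $\mu_\alpha>0$, then either $|u_\alpha|=e^{R_\alpha/\sqrt\tau}$, or $\alpha$ is marked in an active group and $\mu_\alpha\le3\delta$. In an active group, $\prod_{\rm marked}|u_\alpha|\ge e^{-\ell'\Theta}$.

So for small $\delta$, whenever $k_\alpha\to\infty$, the value of $t$ stays away from all roots of $F_{m,k}$. The value on $m\to m+1$ is $p_{m+k}(t)/p_m(t)$, whose log-modulus is then smaller than $1$ in absolute value. Property 2 forces $m_\alpha=o(r)$.

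**Lemma 4.3.** *For generic $\varepsilon_j$ and $R_\alpha$ there is $c_1>0$ such that, at every limit point, the arguments $z_i$ of the layers along the classical orbit of $x_-$ satisfy $c_1\le|1\pm z_i|\le1/c_1$.*

*Proof.* We first show that $x_-$ determines $x_+$ up to signs, even if a layer degenerates.

Let $a\in\mathcal A$ meet the curve $t$ in $2j$ points. Write $t=\eta+\eta^{-1}$ for left multiplication by the curve and $t'$ for right multiplication. Then $a$ is annihilated by
$$\prod_{|i|\le j}\big(t'-\zeta^i\eta-\zeta^{-i}\eta^{-1}\big).$$
At each root of this polynomial in $t'$, the quotient $F_{m,k}(t)/F_{m+j,k-2j}(t')$ is a Laurent polynomial in $\eta$ of bounded degree. Roots collide only when $|\eta|=1$, where $F$ has no zeros because $|c|<1$. Interpolation therefore gives
$$F_{m,k}\,a=\sum_{i\le2j}n_i(t)\,(\mathsf D^ia)\,F_{m+j,k-2j},\qquad\mathsf D=N(t'-t),\tag{4.1}$$
with polynomials $n_i$ of bounded degree.

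Away from the roots of $F$, the ratio $F(t)/F(t+\mathsf D/N)$ converges to $\exp(s\mathsf D)$, with $s$ analytic in $t,\mu,\tau$. So the $n_i$ converge. The elements $\mathsf D^ia$ converge to iterated Poisson brackets.

Flips do not change elements of $\mathcal A$, and the end layers are regular near the unit torus. We can thus move to the left end the square of any monomial of the last triangulation with nonnegative exponents, and the square of any junction curve. The limits of the resulting exact relations express the squared coordinates of $x_+$, and the squares of the junction curves, as analytic functions of $x_-,\mu,\tau$ and the $\varepsilon_j$.

Now count real dimensions. Since $\omega$ is nondegenerate, the $d$ complex parameters of the layers at either end move a given point by a local biholomorphism. Fix a linear stratum of $H$, of dimension $\mathsf f$ in $\mu$.

The condition that some $z_i$ equals $\pm1$ has codimension $2$ among the pairs consisting of $x_-$ and the left parameters. Such pairs therefore form a set of dimension $3d-2$. Choose in addition $\mu$, $\tau$ and $x_+$, which adds $\mathsf f+1+d$. The right parameters are then locally determined, and property 2 determines $\mathsf f$ linear combinations of the $R_\alpha$. So the bad parameters lie in an image of dimension $4d+\#\{\alpha\}-1$, one less than the dimension of the parameter space.

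For the remaining parameters, the set of solutions is compact and avoids $z_i=\pm1$. ∎

### 4.3 Making the layers independent

To apply Proposition 3.2 we must shift each layer separately. Number the layers $1,\dots,I$ from the left. Give layer $i$ an additional integer shift $j_i$ of $\sigma_i$. Choose its sign so that increasing $j_i$ applies a factor $1-\zeta^l\mathbf z_i$, where $\mathbf z_i$ denotes insertion of the argument of that layer.

Move this monomial to the left end. This shows that $\mathbf z_i$ is a scalar times a translation in $b$, in $j_1,\dots,j_{i-1}$, and in the $m_\alpha$ of earlier factors. Half-integer $m_\alpha$ suffice because $\omega(v,Y)\equiv\omega(v,U)\pmod4$ for all $v$.

Choose scales $\kappa_I\ll\dots\ll\kappa_1\ll\kappa_0=o(r)$. Let $Z^{(i)}$ be the supremum of
$$G_i=|\mathbf K|\exp\Big(-H-\sum_{l\le i}A_l|j_l-\kappa_l|\Big)$$
over the domain where $0\le j_i\le2\kappa_i$, $|j_l-\kappa_l|\le\kappa_l(1-\frac{i-l}{2I})$ for $l<i$, and $j_l=0$ for $l>i$.

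**Lemma 4.4.** *For suitable constants $A_i$ we have $Z^{(i)}=e^{O(\kappa_1)}Z$. Moreover $G_i\le Z^{(i)}e^{O(\kappa_{l+1})-|j_l-\kappa_l|}$ for $l<i$, and $G_i\le CZ^{(i)}e^{-|j_i-\kappa_i|}$.*

*Proof.* We use induction on $i$. The function at stage $i$ is obtained from the one at stage $i-1$ by applying $j_i\le2\kappa_i$ factors $1-\zeta^l\mathbf z_i$, each of bounded norm. Taking $j_i=0$ gives a reverse bound. This proves every assertion except the last.

Next we show that the relations used in Lemma 4.3 persist. Write such a relation as $\sum_a\mathcal R_a\mathbf K=0$, where $\mathcal R_a\mathbf z_i=\zeta^a\mathbf z_i\mathcal R_a$ and $|a|\le a_0$. Multiply it on the left by the $j_i$ linear factors and by $a_0$ further ones at each end of their range. Commute this product past each $\mathcal R_a$. The result is an exact relation of bounded length at stage $i$. Since $j_i=o(r)$, its limit is $(1-z_i)^{2a_0}$ times the old limit.

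If $j_i\to\infty$, then $1-z_i$ is the value of an invertible translation and can be canceled. If $j_i$ is bounded, the old relation holds directly. So Lemma 4.3 applies at stage $i$, and $c_1\le|1-z_i|\le1/c_1$.

Take $A_i>2+|\log c_1|$, and use the slope $A_i-1$ in place of $A_i$. If $|j_i-\kappa_i|\to\infty$ at a maximizer, property 2 gives $|1-z_i|\le e^{1-A_i}$ or $|1-z_i|\ge e^{A_i-1}$. Both are impossible. So the supremum with slope $A_i-1$ is at most $CZ^{(i)}$, which is the last assertion. ∎

### 4.4 Changing the level

In $Z^\circ=Z^{(I)}$, all the insertions and shifts of Proposition 3.2 are bounded invertible translations. The near-maximizers lie at distance at least $c\kappa_I$ from the ends of the ranges of the $j_i$.

Let $\kappa_I/r$ tend to $0$ slowly enough. Then the terms of Proposition 3.2 that leave these ranges are $O(e^{-Lr})$ for every $L$, and may be ignored. We keep the $\kappa_i$ fixed on windows of levels of length $\kappa_0$.

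Let $v(\tau)$ be the supremum of $\mathsf v-\partial_NH$ over all nondegenerate classical orbits that satisfy $(*)$ and have $x_\pm$ in the unit torus. We claim that for each $\varepsilon'>0$ there is $T$ such that
$$Z^\circ_r\le\max_{1\le T'\le T}e^{4T'(v+\varepsilon')}Z^\circ_{r-8T'},\tag{4.2}$$
where $v$ is any upper bound for $v(\cdot)$ near $\tau$.

Suppose not. Normalize at maximizers for level $r$ and pass to the limit. We obtain functions $\mathbf F_0\ne0,\mathbf F_1,\mathbf F_2,\dots$, coming from the levels $r,r-8,r-16,\dots$. They satisfy $\mathbf F_T=\mathcal T\mathbf F_{T+1}$, where $\mathcal T$ is the limiting series of Proposition 3.2. The weighted norm of $\mathbf F_T$ is at most $e^{-4T(v+\varepsilon'+\partial_NH)}$.

Hence, in the quotient by the common annihilator of the $\mathbf F_T$, the spectral radius of $\mathcal T$ is at least $e^{4(v+\varepsilon'+\partial_NH)}$. By Gelfand's formula some character attains it. This character is a nondegenerate orbit satisfying $(*)$. It also solves the equations of Proposition 3.2, which only express the invariance of a periodic sum under translation. This contradicts the definition of $v$.

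Iterate (4.2) on each window, and compare $Z^\circ$ with $Z$ at its two ends at the cost $e^{O(\kappa_1)}$. Start at the level $\tau_0r_0$, with $C_K\tau_0\le1$. Since $v(\tau)$ is bounded, Proposition 4.2 follows from the next lemma.

### 4.5 Relationship with the volume

**Lemma 4.5.** *For $\tau\neq1-\varsigma$ we have $2\pi v(\tau)\le K\ell V+C$.*

*Proof.* An orbit gives a local system on each block, twisted at each factor with $\mu_\alpha>0$. By (3.2), the number $2\pi(\mathsf v-\partial_NH)$ is a sum of the following terms.

- The sum of $\pm D(z_i)$ over all layers.
- A bounded term from the two ends. The part involving $b$ vanishes by property 3.
- A term $O(\delta)$ for each active group.
- For each factor, with $\arg c=\tau^{-1}\arg c_0$, the term
$$-2\pi\mu_\alpha\log|u_\alpha|+\frac{\pi R_\alpha\mu_\alpha}{\sqrt\tau}+\arg c\,\log\Big|\frac{p_0(t)}{u_\alpha}\Big|.$$

If $|u_\alpha|=e^{R_\alpha/\sqrt\tau}$, the last logarithm is $O(\mu_\alpha/|u_\alpha|)$, so this term is nonpositive. Otherwise it is $O(\delta)$ by $(*)$. So a junction contributes at most a constant $C_2$, which depends only on its number of layers. It contributes $0$ if all its $\mu_\alpha$ vanish.

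Put $C_3=10(C_1+C_2+1)$. Call a block *bad* if its volume is at most $\ell V-C_3$, and *good* otherwise. Choose $\ell$ so large that, by Proposition 2.2, a good block passes through a fixed compact neighborhood of $\rho_0$. The character at its end then lies in a compact set that depends only on $\ell$. Choose $e^R$ much larger than the traces of the $t_i$ on this set.

Consider the junction following a good block. Going through its factors in order, $(*)$ shows that each has $\mu_\alpha\le3\delta$ and twists by $O(\delta)$. All its $\mu_\alpha$ vanish unless its group is active. So, outside the active groups, a run of $k$ good blocks carries a single representation, and contributes at most $k\ell V+C_1$.

Now consider a run of good blocks inside an active group. By (2.3), a factor contributes a difference of two cone volumes plus a term that tends to $0$ with $\delta$. The prism between two labelings of the surface, coned off at the fixed point of the curve, is unchanged by the twist. So changing the labels changes the contribution of the whole run only by the prisms at its two ends.

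Use non-atomic labels, for which the volumes are continuous in the representation. The run has at most $\ell'$ blocks, with bounded characters. By compactness, for small $\delta$ it obeys the estimate of Proposition 2.2, with a larger absolute constant that we also call $C_1$.

Take $\Theta$ so large that $\prod_{\rm marked}|u_\alpha|\le e^\Theta$ at each junction when $\tau\ge1-\varsigma$. By $(*)$, this product is at least $e^{-2\Theta}$ at a third or more of the junctions of an active group. The polynomial of Proposition 4.1 vanishes on $\mathcal G$. So there is a neighborhood $\mathcal U$ of $\rho_0$, depending only on $\Theta$, that is avoided at each such junction following a good block.

Therefore an active group with $j$ bad blocks contributes at most
$$\ell'\ell V+C_1+1-\tfrac12C_3j-\eta\big(\tfrac13\ell'-(2T+1)(j+1)\big)_+.$$
For large $\ell'$ this is at most $\ell'\ell V-C_3$, whatever $j$ is.

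Each active group, and each bad block outside the active groups, thus pays for the constant $C_1$ of the run that follows it. Only the first run is left unpaid. ∎

### 4.6 Proof of Proposition 4.1

Let $P_0$ be the inserted element. Then $(P_0B)^\ell=PB^\ell$, where
$$P=\prod_a(t_{i_a}-\gamma_a)^{k_a}\,w',$$
and $w'$ is a combination of words. Their degrees, and the logarithm of the total modulus of their coefficients, are $O(\sum k_a+\deg w)$. It suffices to bound the spectral radius of $B^\ell P$ on $V_n$.

Write $(B^\ell P)^K=GB^{K\ell}$ with $G\in\mathcal S$, and consider the map
$$\mathcal M(a)=G\,f^{K\ell}(a)\,G^\dagger.$$
Here $\dagger$ is the antilinear anti-automorphism fixing curves.

*Passing to a finite-dimensional quotient.* For a simple arc $\alpha$ with distinct ends, $\alpha^{4r}$ is transparent and depends only on the homotopy class of $\alpha$ [LP, Theorem 1 and the transparency theorem].

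Every matrix coefficient on $V_n$ is a Kauffman bracket in $S^3$, after embedding $\Sigma\times I$ and adding a fixed skein. Remove from $S^3$ a ball that touches the marked intervals. This extends the matrix coefficient to a map from $\mathcal A$ to the skein algebra of a marked disk. There $\alpha^{4r}$ becomes a central element that depends only on the ends of $\alpha$.

Compose with a functional on the disk algebra that is $1$ on the empty skein and has a fixed generic central character. We obtain nonzero constants $\kappa_\alpha$, depending only on the ends, such that the ideal $\mathcal J=(\alpha^{4r}-\kappa_\alpha)$ is $f$-invariant and $\mathcal J\cap\mathcal S$ annihilates $V_n$.

The triangulation $\Delta$ has no loops, so $\mathcal A/\mathcal J$ is spanned by the monomials $x^u$ with exponents in $[0,4r)$. The image of $\mathcal S$ in $\mathrm{End}(V_n)$ is an $\mathcal M$-invariant subquotient of $\mathcal A/\mathcal J$. It contains the diagonal matrix units of the pants basis. So the $2K$-th power of the spectral radius of $B^\ell P$ is at most the norm of $\mathcal M$ on $\mathcal A/\mathcal J$.

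*Bounding that norm.* The element $\mathcal M(x^u)$ has degree $O(r)$. Its Laurent coefficients are therefore bounded by $r^{O(1)}$ times the norms of $\pi_\xi\mathcal M(x^u)$, for finitely many generic $\xi$.

Each of these is a product of layers, times a monomial, times a mirror-image product. By the conjugation identity for $\varphi_N$, the mirror-image product obeys the same bound as the first. The end layers cost $e^{Cr}$.

Expand $w'$ in ordered monomials by Lemma 2.1, and then in the $F_{0,k}$. Also write $(t-\gamma)^k=\sum_jb_jF_{0,k-j}$, where $|b_j|\le C^k\binom kj(C\varsigma)^j$. Take $\varsigma$ small compared with $e^{-\ell'\Theta}$. Proposition 4.2 then bounds the spectral radius of $B^\ell P$ by
$$\exp\Big(\frac N{2\pi}\Big(\ell V+\frac CK\Big)+o(r)\Big)\,e^{-\Theta\min k_a}\,C^{\sum k_a+\deg w},$$
where the last constant does not depend on $\Theta$. Let $K\to\infty$, take $\ell$-th roots, and choose $\Theta$ large. ∎

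## 5. A lower bound with insertions

Call an element of $\mathcal S$ *even* if it is a combination of multicurves that are null-homologous mod $2$.

**Proposition 5.1.** *There is a finite set of even elements $P$ such that $\max_{n,P}|\mathrm{Tr}_n(P)|\ge e^{-o(r)}$.*

### 5.1 The state sum

Subdividing the Epstein–Penner decomposition and adding flat tetrahedra gives an ideal triangulation of $X$ [PP]. Its dihedral angles are nonnegative, they sum to $2\pi$ around each edge, and the total volume is $V$.

Put odd labels $n_e$ on the edges, and let $u$ be the quantum $6j$-symbol of a tetrahedron, normalized as in [CY]. Let $T_1,\dots,T_4$ and $Q_1,Q_2,Q_3$ be the half-sums of the labels over the faces and the quadrilaterals. Up to a phase and a power of $r$,
$$u=\prod_{\rm faces}\Delta_i\cdot\sum_\kappa F,\qquad\Delta_i^2=\frac{\prod_{e\subset i}S(T_i-n_e+\frac12)}{S(T_i+\frac12)},$$
$$\frac1F=\prod_{i=1}^4S(\kappa-T_i+\tfrac32)\prod_{j=1}^3S(Q_j-\kappa)\cdot S(2N-\kappa).$$

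The symbol $u$ is the value of a tetrahedral graph in $S^3$. By [BP], any link in the complement of this graph reduces to the empty link and one further curve. The coefficients are polynomials in the meridians $t_e=-q^{n_e}-q^{-n_e}$. Let $u_0=u$, and let $u_1$ be the value with that curve inserted.

As a function of one label $n$, the symbol satisfies the three-term recurrence of [KR]. Together with the commutation relation of [BP], it reads
$$v_++v_-=[n](t'-b)\,u,\qquad u_1=b'u-\frac{q^{-n-1}v_++q^{n-1}v_-}{[n]}.\tag{5.1}$$
Here $v_\pm=E(n\pm1)\,u(n\pm2)/[n\pm1]$, and $t'$ is the meridian of the opposite edge. The functions $b,b'$ are rational in the meridians, with denominators $[n\pm1]$. Up to a constant, $E(m)^2$ is the product of the factors $[(m\pm n_a\pm n_b)/2]$ over the two faces containing the edge. For the other five labels the same holds, with $u_1$ replaced by a constant multiple of $u_1$ plus a polynomial times $u$.

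For two solutions of (5.1), the Wronskian $u_0u_1^\vee-u_1u_0^\vee$ is a fixed multiple of $uv_+^\vee-v_+u^\vee$. So it is invariant under each shift by $2$.

For $\boldsymbol\epsilon\in\{0,1\}^{\text{tetrahedra}}$, put
$$G^{\boldsymbol\epsilon}(n)=\prod_e[n_e]\prod_Tu_{\epsilon_T}.$$
For a polynomial $P$ in the $t_e$, the sum $\sum_nPG^{\boldsymbol\epsilon}$ is, up to a power of $r$, the invariant of the double $DX$ with a skein inside it [Ro].

Each face occurs twice, so the square roots cancel and
$$G(n+2e)=\mathsf A_e(n)\,G(n).\tag{5.2}$$
The matrices $\mathsf A_e$ are rational in the $q^{n_e}$. Their denominators are products of the *wall factors* $[n_e+j]$ and $[(n_a\pm n_b\pm n_c+j)/2]$.

By (5.1), the system (5.2) has two kinds of symmetry.

- The sign changes $n_e\to-n_e$. We extend $G$ to all odd labels mod $2r$ as an even function, equal to zero on inadmissible labels.
- The translations $n\to n+N\varkappa$, where $\varkappa$ is a mod $2$ function on the edges with even sum on each face. Here $u_1$ is multiplied by the sign given by its homology class. Each tetrahedron around $e$ contributes to $\mathsf A_e$ the sign of $\varkappa$ on the edge opposite $e$. These signs multiply to $1$, since the link of $e$ is a boundary.

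### 5.2 A dual solution

For complex labels $y$ with real parts near $N$, define
$$u^\vee(y)=\prod_i\Delta_i^\vee\int\prod_iS(\kappa-T_i-\tfrac12)\prod_jS(Q_j-\kappa+1)\,S(2N-\kappa+1)\,d\operatorname{Im}\kappa,$$
$$(\Delta_i^\vee)^2=\frac{S(T_i+\frac12-N)}{\prod_{e\subset i}S(T_i-y_e+\frac12)}.$$
The contour is a vertical line that separates the two families of poles.

**Lemma 5.2.** *The function $u^\vee$ satisfies the same relations (5.1) as $u$.*

*Proof.* Consider the products $Fg$, where $g$ is rational in $q^{2\kappa}$, bounded at $0$ and $\infty$, and has at most simple poles where one of the eight arguments of $S$ vanishes. They form a space of dimension $9$. It contains $F$ with any one label shifted by $\pm2$.

The ratio $F(\kappa+1)/F(\kappa)$ tends to $q^{\mp2}$ at the two ends. So this space contains the differences $(Fg')(\kappa+1)-(Fg')(\kappa)$, where $g'$ has at most simple poles at $0$, at $\infty$, and at the four points coming from the arguments that decrease with $\kappa$. These differences form a subspace of dimension $7$.

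The sums $\sum F(n)$ and $\sum F(n+2e)$ are independent over the rational functions. Indeed, the discriminant of (5.1) at $q=1$ is a square times the Gram determinant, which is not a square. So every linear relation among these sums comes from such a difference. It therefore also holds for the integral of any function with the same shift ratios as $F$.

The integrand of $u^\vee$ has the shift ratios of $F(-y,-\kappa)$. Up to sign, $\Delta_i^\vee$ has those of $\Delta_i(-y)$. The relations are invariant under $y\to-y$. ∎

Define $u_1^\vee$ by (5.1), and put
$$G^{\vee,\boldsymbol\epsilon}(y)=\prod_e[y_e]e^{-\pi iy_e}\prod_Tu^\vee_{\epsilon_T}.$$

We now fix the signs. Take real labels close to $N$ and at distance $\asymp N$ from it, on either side. The terms of $\sum F$ then have constant sign and a strictly concave exponent [C]. The signs of the $\Delta_i^2$ cancel the phases $i^{-\sum(n_e-1)}$ of the symbols, so $\prod_Tu$ has constant sign.

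By Laplace's method and Schläfli's formula, $|u(n+2)/u(n)|\to e^{-l}$ in the direction away from $N$, where $l>0$ is the edge length. The integral $u^\vee$ has the opposite exponent, and its vertical contour is one of steepest descent. So $u^\vee>0$, its ratio tends to $e^{l}$, and $|u|u^\vee=e^{o(r)}$. This has two consequences.

- The functions $|u|$ and $u^\vee$ satisfy (5.1) with the same sign of $E$. So $G^\vee$ satisfies (5.2).
- For integers $y_e>N$ near $N$, let $x_e=y_e$ if $y_e$ is odd and $x_e=y_e-r$ otherwise. The Wronskians of $|u(x)|$ and $u^\vee(y)$ have size $e^{o(r)}$ and the same phase for all parities.

Moreover $[|x_e|]\,e^{-\pi iy_e}=-[y_e]$ for both parities. Let $\mathcal W(x,y)$ be the pairing of $G(x)$ with $G^\vee(y)$ by the product of the Wronskians, divided by $\prod[y_e]^2$. We conclude that, for fixed $y_0$,
$$\Big|\sum_{y\in\{y_0,y_0+1\}^{\rm edges}}\mathcal W(x(y),y)\Big|=e^{o(r)}.\tag{5.3}$$
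Here $y_0$ is an integer at bounded distance above $N$. The Wronskians are constant under shifts, so they may be evaluated farther from $N$.

**Lemma 5.3.** *Let $y_e=N+O(1)+iNl_e/\pi$ stay at a distance at least $1/4$ from the zeros of the wall factors. Then $|G^\vee(y)|\le r^Ce^{C|l|}e^{-NV/\pi}$.*

*Proof.* For $0\le\beta\le\frac\pi2$ and $|\phi|\le\frac\pi2-\beta$ we have
$$\operatorname{Re}\Lambda(\beta+iy)\ge\tfrac12\big(\Lambda(2\beta)+\Lambda(\tfrac\pi2-\beta+\phi)+\Lambda(\tfrac\pi2-\beta-\phi)\big)+\phi y.\tag{5.4}$$
This is the tangent line of a convex function of $y$, whose derivative is $\arctan(\cot\beta\tanh y)$.

Let a tetrahedron have angles $\theta_1,\theta_2,\theta_3$, where $\theta_j$ is on the pair of edges missing from $Q_j$. Let $\psi$ be the Brocard angle, given by $\cot\psi=\sum\cot\theta_j$, with $\psi=0$ for a flat tetrahedron. Put the contour at $\pi\operatorname{Re}\kappa/N=2\pi-\psi/2+O(1/N)$.

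Apply (2.4) and (5.4) with the following slopes:

- $\phi=\psi/2$ for the four factors containing $T_i$;
- $\phi=(\pi+\psi)/2-\theta_j$ for the factor containing $Q_j$;
- $\phi=(\psi-\pi)/2$ for the last factor.

The coefficient of $\operatorname{Im}\kappa$ vanishes, and the coefficient of each $l_e$ is half the angle at $e$. The constant term is
$$\tfrac12\sum_j\big(\Lambda(\psi)-\Lambda(\theta_j)+\Lambda(\theta_j-\psi)\big)=\sum_j\Lambda(\theta_j).$$
To see this equality, differentiate using $\sin(\theta_j-\psi)/\sin\psi=\sin^3\theta_j/\prod_k\sin\theta_k$, and note that both sides vanish on flat tetrahedra.

The integrand decays exponentially for $|\operatorname{Im}\kappa|>CN(1+|l|)$. The $\Delta_i^\vee$ contribute only to the error, since $\operatorname{Re}\Lambda(\frac\pi2+iy)=0$. Multiplying over the tetrahedra gives $r^Ce^{C|l|}\exp(-NV/\pi-N\sum l_e)$. The factors $e^{-\pi iy_e}$ cancel the last sum. ∎

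### 5.3 The pairing

Let $\mathcal D_p$ be the product of the wall factors with shifts $|j|\le p$, each raised to the power $2(p-|j|)$. It is a Laurent polynomial in the $q^{n_e}$, invariant under both kinds of symmetry.

Let $\mathcal N_p$ be the space of bilinear expressions in $G(x)$ and $G^\vee(y)$ whose coefficients are
$$\mathcal D_p(x)\cdot(\text{Laurent polynomial in }q^x)\cdot(\text{rational function of }q^y\text{ with wall denominators}).$$
Let $\mathsf T_e$ shift $x_e$ and $y_e$ by $2$, acting through (5.2). The $\mathsf T_e$ commute and map $\mathcal N_p$ to $\mathcal N_{p-C}$. Because of the factor $\mathcal D_p$, this formal action agrees with the actual shift at every lattice point $x$.

Number the edges $1,\dots,\mathsf E$. The elements $1-q^{x_e-y_e}$ form a regular sequence and commute with the $\mathsf T_e$. Modulo all of them, the element
$$\omega_0=\frac{\mathcal D_p(x)}{\mathcal D_p(y)}\,\mathcal W(x,y)$$
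is invariant under every $\mathsf T_e$.

Let $d$ be the Koszul differential of the operators $\mathsf T_e-1$. Define $j$-cochains $\omega_j$ inductively by
$$d\omega_{j-1}\equiv(1-q^{x_j-y_j})\,\omega_j\pmod{1-q^{x_e-y_e},\ e>j}.$$
By regularity, each $\omega_j$ is closed modulo the same ideal, so the construction continues. The coefficients of the $\omega_j$ are $r^{O(1)}$.

The factor $1/\mathcal D_p(y)$ decays like $e^{-cp^2|l|}$, while the construction introduces growth at most $e^{Cp|l|}$. So for a large fixed $p$, Lemma 5.3 makes all the integrals below converge. We integrate over $\operatorname{Re}y_e=y_0-\frac14$, with $y_0-N$ larger than all the shifts that occur.

Let $I_j$ be the component $(1,\dots,j)$ of $\omega_j$, summed over $x_1,\dots,x_j$ and integrated over $y_1,\dots,y_j$. The other variables satisfy $q^{x_e}=q^{y_e}$.

In the defining equation of $\omega_j$, the terms with $\mathsf T_i-1$ for $i<j$ contribute nothing to $I_j$. The term with $\mathsf T_j-1$ contributes the residues of $(1-q^{x_j-y_j})^{-1}$ at $y_j=y_0$ and $y_j=y_0+1$. So $I_j$ is a constant multiple of $r$ times the sum of $I_{j-1}$ over these two values. By (5.3),
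$$|I_{\mathsf E}|=e^{o(r)}.$$

Now apply a translation $\varkappa\ne0$ to the $x$-dependence of $\omega_{\mathsf E}$. This amounts to replacing $G$ by its translate. The same computation then evaluates $G$ at labels that are near $0$ or $r$ on the support of $\varkappa$, and near $N$ elsewhere. Some face has exactly two edges in the support, and is therefore inadmissible. So the result is $0$.

Hence we may average the $x$-dependence of $\omega_{\mathsf E}$ over both kinds of symmetry, and this changes $I_{\mathsf E}$ only by a constant factor. The averaged coefficients are polynomials in the $t_e$, and the corresponding links in $DX$ are null-homologous mod $2$.

The $y$-integrals are at most $r^Ce^{-NV/\pi}$. So one of finitely many null-homologous links in $DX$ has invariant at least $e^{NV/\pi-o(r)}$.

### 5.4 Proof of Proposition 5.1

A null-homologous link can be isotoped into a neighborhood of a surface that it bounds. Expanding there, it becomes a combination of graphs with even colors.

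Cut $DX$ along $\partial X$, and use the basis in which the crossing strands are attached to the cores of solid tori. The invariant becomes a sum of $r^{O(1)}$ products of two invariants of the filled mapping torus, with coefficients $r^{O(1)}$. In each of the two, push the strands that cross the base fiber to a core and fuse them with it. This gives $\mathrm{tr}(BO|V_n)$, where $O$ is a bounded even graph in $\Sigma\times I$ with legs of color $2$ on the vertical strands.

The legs can be removed. Along a vertical strand the label returns to its initial value. So there is a leg that keeps the label, or two consecutive legs that change it and restore it. The algebra $\mathrm{End}(n\otimes2)$ is spanned by powers of the double braiding, whose eigenvalues are distinct roots of unity of order $O(r)$. Hence these legs can be replaced by strands that encircle the vertical strand, with coefficients $r^{O(1)}$.

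What remains is a combination of finitely many even elements. ∎

## 6. Asymptotics

### 6.1 Removing the insertion

The even subalgebra at $A=1$ is the ring of $PSL_2(\mathbb C)$ characters. Choose even elements $g_1,g_2,\dots$, finitely many, that generate its associated graded ring and vanish at $\rho_0$. Every even element is then a polynomial in them, with coefficients regular at $A=1$. Let $|w|$ be the length of a word in these letters.

**Lemma 6.1.** *For every $\varepsilon>0$ there is $\delta>0$ such that $|\mathrm{Tr}_n(w)|\le e^{o(r)}\varepsilon^{|w|}$ whenever $|w|\le\delta r$.*

*Proof.* The $t_i$ separate characters. So there are finitely many products $h_1,\dots,h_m$ as in Proposition 4.1 whose common zero set is $\mathcal G$. By the Nullstellensatz, for some $j$, every product of $j$ letters has the form $\sum h_ia_i+(A-1)a_0$.

A word of length $jk$ is thus a sum of $C^k$ words in the $t_i$ and the linear factors of the $h_i$. Each contains at least $k/(m+1)$ copies of one $h_i$, or that many factors $A-1$. By Lemma 2.1, the bound of Proposition 4.1 holds whatever the order of the factors. Since its constant $C$ does not depend on $\varepsilon$, the lemma follows. ∎

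The element $b_i=\partial_i^2-4$ vanishes at $\rho_0$ and acts on $V_n$ by $(q^{n_i}-q^{-n_i})^2$. The $b_i$ are local coordinates on the character variety of $X$, which is smooth at the complete structure [MP]. Write $\rho_b$ for the corresponding character. Since $H^1(X;\mathrm{ad})=H^1(\Sigma;\mathrm{ad})^f$, the cotangent space of the characters of $\Sigma$ at $\rho_0$ is spanned by the $b_i$ and the $g_a-f(g_a)$.

**Lemma 6.2.** *Let $P$ be even. If $b$ stays outside a fixed neighborhood of $0$, then $\mathrm{Tr}_n(P)$ is exponentially small. On a fixed small polydisk there are holomorphic functions $P_r(b)$, converging uniformly to $P(\rho_b)$, with*
$$\mathrm{Tr}_n(P)=P_r(b)J(n)+O(e^{-cr}).$$

*Proof.* For the first assertion, apply Lemma 6.1 to $b_i^kP$ with $k\asymp r$.

For the second, write the first letter of a nonempty word $g_aw$ as a combination of the $b_i$, the $g-f(g)$, words of length at least $2$, and an error $O(1/r)$. Replace $b_i$ by its scalar value. By (2.1), we may replace $(g-f(g))w$ by the commutator $[w,f(g)]$. This commutator is a sum of $O(|w|)$ words of length at least $|w|-1$, with coefficients $O(1/r)$.

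Give a word the norm $\varepsilon_1^{|w|}$. For $|w|\le\delta r$, this substitution has norm at most
$$C\big(|b|/\varepsilon_1+\varepsilon_1+\delta/\varepsilon_1^2+o(1)\big),$$
which is at most $\frac12$ if $\varepsilon_1$, and then $|b|$ and $\delta$, are small.

Iterate it, stopping at the empty word and at words of length near $\delta r$. The coefficient of the empty word is $P_r(b)$. The long words contribute $O(e^{-cr})$, by Lemma 6.1 with $\varepsilon=\varepsilon_1/2$. Evaluation at $\rho_b$ is invariant under the limiting substitution, so $P_r(b)\to P(\rho_b)$. ∎

With Proposition 5.1 this gives $\max_n|J(n)|=e^{o(r)}$.

### 6.2 A difference equation in the colors

Put $x_i=n_i-N$. Let $u_i$ and $v_i$ be the logarithmic holonomies of $\partial_i$ and of the vertical curve $\lambda_i$ on the $i$-th cusp. We take $u_i=4\pi ix_i/r$, so that $v_i$ is a holomorphic function of $x/N$ near $0$.

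**Lemma 6.3.** *The function $J$ is exponentially small outside any fixed neighborhood of $x/N=0$. Near $0$,*
$$J(n+2e_i)=\mathcal L_i(x)J(n)+O(e^{-cr}).$$
*The function $\mathcal L_i$ is holomorphic on a polydisk of radius $\asymp N$ and converges to $e^{v_i}$, for a suitable orientation of $\lambda_i$. It is even in the other variables and satisfies $\mathcal L_i(x_i)\mathcal L_i(-x_i-2)=1$.*

*Proof.* We drop the index $i$. Let $\alpha,\beta$ be framed arcs from the $i$-th vertical strand to itself. Choose them null-homologous mod $2$, and such that their holonomies move the cusp point.

Attach both ends of $\alpha$ to the strand, through the color $2$, so that the label changes by $\pm2$. This gives operators $a_\alpha^\pm:V_n\to V_{n\pm2}$.

The composite $a_\beta^-a_\alpha^+$ contains the projector of $n\otimes1\otimes1$ onto the channel $n+2$. Let $\mathsf B_1$ and $\mathsf B_2$ be the double braidings of the first and second strand with everything before it. Then the projector is
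$$\frac{(q\mathsf B_1-q^{-n})(q\mathsf B_2-q^{-n-1})}{(q^n-q^{-n})(q^{n+1}-q^{-n-1})}.$$
Let $\mathcal R(n;\beta,\alpha)\in\mathcal S[q^{\pm n}]$ be the numerator, closed up by $\alpha$ and $\beta$. The projector onto the channel $n-2$ is given by the same formula with $n\to-n$.

The composites $a^-a^+$ on $V_n$ and $a^+a^-$ on $V_{n+2}$ are both the corresponding $\mathcal R$ times one and the same scalar. This scalar is a theta symbol divided by a constant multiple of $[n][n+1][n+2]$. With $\alpha'=f^{-1}(\alpha)$, cyclicity of the trace therefore gives
$$\mathrm{Tr}_n\mathcal R(n;\beta,\alpha)=\mathrm{Tr}_{n+2}\mathcal R(-n-2;\alpha',\beta).\tag{6.1}$$
Exchanging raising and lowering gives the same identity with $n$ replaced by $-n-2$.

Each term of $\mathcal R$ becomes even after multiplication by a power of $\partial_i$, which acts by a scalar. So Lemma 6.2 applies.

Let $h$ be the lift of the boundary holonomy with eigenvalues $q^{\pm n}$. Write $h-q^{-n}=\mathbf v\otimes\langle\mathbf v',\cdot\rangle$, where $\mathbf v,\mathbf v'$ are eigenvectors. The classical limit of $\mathcal R(n;\beta,\alpha)$ is
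$$\pm\mathrm{tr}\big(\beta(h-q^{-n})\alpha(h^{-1}-q^{-n})\big)=\pm\langle\mathbf v,\beta\mathbf v\rangle\langle\mathbf v',\alpha\mathbf v'\rangle.$$
This is nonzero near the complete structure, where $h$ is a nontrivial parabolic. The sign depends only on the framings, so it is the same on both sides of (6.1). The arc $\alpha'$ is conjugate to $\alpha$ by $\lambda^{\pm1}$. So the ratio of the two coefficients in (6.1) tends to $e^{\pm v}$.

Let $\mathcal L$ be the geometric mean of the ratios obtained from (6.1) and from its reflection. It has the stated symmetry.

By Lemma 6.2, it remains to treat the labels for which $b$ is small and some $n_i$ is near $0$ or $r$. For $n_i=1$ there is no lowering channel, and for $n_i=r-2$ the raising channel is negligible. The corresponding $\mathcal R$ acts as zero, although its classical limit is nonzero. Lemma 6.2 then gives $J=O(e^{-cr})$ at these labels. The recurrence propagates this over $c'r$ steps. ∎

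**Proposition 6.4.** *On a polydisk of radius $\asymp N$ there are holomorphic functions $\Psi_r$, even in each variable, with*
$$J(n)=J_r^0\,e^{\Psi_r(x)}+O(e^{-cr}),\qquad|J_r^0|=e^{o(r)}.$$
*Moreover $\Psi_r(N\,\cdot)/N$ converges uniformly to a function $\psi$ with $\psi(0)=0$ and $\partial_i\psi=v_i/2$. The Hessian of $\operatorname{Re}\psi$ on the real points is negative definite at $0$.*

*Proof.* The Euler–Maclaurin series, truncated at order $\asymp r$, solves
$$\Psi(x_i+2)-\Psi(x_i)=\log\mathcal L_i$$
holomorphically, up to $O(e^{-cr})$. By the symmetry of $\mathcal L_i$, we may replace the solution by its even part. Sum these solutions along a path from a lattice point near $0$ that changes one coordinate at a time. On a small polydisk the accumulated error is still exponentially small.

The maximum of $|J|$ is $e^{o(r)}$, and it is attained at $x=o(r)$. So $|J_r^0|=e^{o(r)}$. The upper bound in Proposition 4.1 then gives $\operatorname{Re}\psi\le0$ on the real points. The Hessian of $\operatorname{Re}\psi$ at $0$ is diagonal, and its entries are nonzero multiples of the imaginary parts of the cusp shapes [NZ]. So it is negative definite. ∎

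### 6.3 Proofs of Theorems 1.1 and 1.2

For a Schwartz function $g$ on $\mathbb R^\nu$ that is even in each variable, put
$$\mathcal Zg(x)=\sum_{j\in\mathbb Z^\nu}(-1)^{\sum j_i}g(x+rj).$$
Evaluate it at $x=n-N$ with $n$ odd. At such points, and up to constant phases, $e^{\pi ix^2/r}$ is the twist and $\cos(2\pi xx'/r)$ is $\sin(2\pi nn'/r)$. By the Poisson Summation Formula, $\mathcal Z$ therefore intertwines the metaplectic action of $SL_2(\mathbb Z)^\nu$ with its action in the TQFT, up to phases.

Let $g=\chi J_r^0e^{\Psi_r}$, where $\chi$ is an even cutoff equal to $1$ near $x/N=0$. Then $J=\mathcal Zg+O(e^{-cr})$. The action in the TQFT is unitary. So, for the metaplectic operator $\mathbf U$ of the filling,
$$|\mathrm{RT}_r(M,L,\mathbf m)|=e^{NV/2\pi+O(\log r)}\,\big|\mathcal Z\mathbf Ug(x')+O(e^{-cr})\big|,\tag{6.2}$$
where $x'=\mathbf m+1-N$ and $c$ does not depend on the slopes.

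Write $s_i=\mathsf a\,\partial_i+\mathsf c\,\lambda_i$ and choose $\mathsf a\mathsf d-\mathsf b\mathsf c=1$. If $\mathsf c=0$, then $\mathbf U$ multiplies by a phase in this variable. Otherwise its kernel is
$$|\mathsf cr|^{-1/2}\exp\Big(\frac{\pi i(\mathsf ax^2-2xx'+\mathsf dx'^2)}{\mathsf cr}\Big).$$
The orientation conventions agree, because a boundary twist multiplies $J$ by $e^{\pi ix^2/r}$ and replaces $v$ by $v+u$.

Put $\vartheta_i=4\pi x_i'/r$. The saddle point equations for $\mathbf Ug(x')$ are
$$\mathsf au_i+\mathsf cv_i=i\vartheta_i.$$
These are the equations of the cone manifold with cone angles $|\vartheta_i|$. We distinguish two cases, for a small $\epsilon_1$ that is independent of the slopes.

*Case 1: $|\vartheta_i|\le\epsilon_1|s_i|$ for all $i$.* The solution is then $O(\epsilon_1)$. Translate the central part of the real contour so that it passes through the solution.

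On the translated contour, the real part of the exponent of the kernel is linear. So the real part of the total exponent is strictly concave, with its maximum at the saddle point. The imaginary part of the equations gives $(\mathsf a/\mathsf c)\operatorname{Re}u_i=-\operatorname{Re}v_i$. Hence the translation changes the exponent near the cutoff by only $O(\epsilon_1r)$, uniformly in the slopes. The part of the contour near the cutoff is therefore $O(e^{-cr})$.

The saddle point method now applies. The derivative of $\log\mathbf Ug$ in $x_i'$ tends to $(\mathsf bu_i+\mathsf dv_i)/2$, which is half the complex length of the core, up to sign. By Schläfli's formula, and since the exponent vanishes at $\vartheta=0$,
$$|\mathbf Ug(x')|=\exp\Big(\frac r{4\pi}\big(\mathrm{Vol}(M_{L_{|\vartheta|}})-V\big)+o(r)\Big).\tag{6.3}$$
This volume is strictly decreasing in each $|\vartheta_i|$.

*Case 2: $|\vartheta_i|>\epsilon_1|s_i|$ for some $i$.* If $\mathsf c=0$, then $g$ itself is exponentially small there. Otherwise, shift $x_i/N$ by $\pm i\epsilon_2/(1+|\mathsf a/\mathsf c|)$. This gains $c\epsilon_1\epsilon_2r$ in the exponent and loses at most $C\epsilon_2^2r$. So $|\mathbf Ug(x')|\le e^{-cr}$, with $c$ independent of the slopes.

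The same estimate holds after applying finitely many derivatives and multiplications to $g$. This gives polynomial decay in $x'/r$, so these terms of $\mathcal Z\mathbf Ug$ sum to $O(e^{-cr})$.

*Proof of Theorem 1.1.* Choose $\epsilon\ll\epsilon_1$ so small that $V-\mathrm{Vol}(M_{L_{\boldsymbol\theta}})$ is below $4\pi$ times each of the exponents $c$ above. The terms of $\mathcal Z\mathbf Ug(x')$ have limiting angles $|\pm\theta_i+4\pi j_i|$, which are at least $\theta_i$. If all $\theta_i<2\pi$, the term $j=0$ dominates exponentially, and (6.2) and (6.3) give the result.

Suppose $\theta_i=2\pi$ for some $i$, and put $k_i=\min(m_i+1,\,r-m_i-1)$, so that $1\le k_i=o(r)$. In this variable there are two leading terms. They have opposite signs and are evaluated at $N-k_i$ and $N+k_i$. Their ratio is $\exp(-k_i(\mathbf l_i+o(1)))$, where the complex length $\mathbf l_i$ of the core has positive real part.

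In the variables with $k_i\to\infty$, one of the two terms dominates. The variables with bounded $k_i$ contribute a factor that tends to $\prod(1-e^{-k_i\mathbf l_i})\ne0$. So the sum has the size of its largest term. ∎

*Proof of Theorem 1.2.* Give the cores of the filled cusps the color $0$, which corresponds to $\theta_i=2\pi$. On the other cusps use the slopes $\partial_i$. Then $\mathrm{TV}_r(M)$ is a constant times the sum of $|\mathrm{RT}_r|^2$ over the $r^{O(1)}$ colorings of the other cores.

By the two cases above, every term is at most $e^{r\mathrm{Vol}(M)/2\pi+o(r)}$. By Theorem 1.1, the colorings with limiting angle $0$ attain this bound. ∎

## References

[BDKY] G. Belletti, R. Detcherry, E. Kalfagianni, T. Yang, *Growth of quantum 6j-symbols and applications to the volume conjecture*, J. Differential Geom. 120 (2022).

[BHMV] C. Blanchet, N. Habegger, G. Masbaum, P. Vogel, *Topological quantum field theories derived from the Kauffman bracket*, Topology 34 (1995).

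[BP] D. Bullock, J. Przytycki, *Multiplicative structure of Kauffman bracket skein module quantizations*, Proc. AMS 128 (2000).

[C] F. Costantino, *6j-symbols, hyperbolic structures and the volume conjecture*, Geom. Topol. 11 (2007).

[CY] Q. Chen, T. Yang, *Volume conjectures for the Reshetikhin–Turaev and the Turaev–Viro invariants*, Quantum Topol. 9 (2018).

[CZ] Q. Chen, S. Zhu, *On the asymptotic expansions of various quantum invariants III*, preprint.

[DKY] R. Detcherry, E. Kalfagianni, T. Yang, *Turaev–Viro invariants, colored Jones polynomials and volume*, arXiv:1701.07818.

[FG] V. Fock, A. Goncharov, *The quantum dilogarithm and representations of quantum cluster varieties*, Invent. Math. 175 (2009).

[GMWY] H. Ge, Y. Meng, C. Wang, Y. Yang, preprint on the volume conjecture for Dehn fillings of twist knots.

[GZ] S. Garoufalidis, D. Zagier, *Knots, perturbative series and quantum modularity*, SIGMA 20 (2024).

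[Ka] R. Kashaev, *The non-compact quantum dilogarithm and the Baxter equations*, J. Stat. Phys. 102 (2001).

[KR] A. Kirillov, N. Reshetikhin, *Representations of the algebra $U_q(sl(2))$, q-orthogonal polynomials and invariants of links* (1989).

[LMSWY] T. Liu, S. Ming, X. Sun, B. Wu, T. Yang, *Turaev–Viro invariant from the modular double of $U_q\mathfrak{sl}(2;\mathbb R)$*, arXiv:2508.05120.

[LP] T. Lê, J. Paprocki, *On Kauffman bracket skein modules of marked 3-manifolds and the Chebyshev–Frobenius homomorphism*, arXiv:1804.09303.

[MP] P. Menal-Ferrer, J. Porti, *Local coordinates for $SL(n,\mathbb C)$ character varieties of finite volume hyperbolic 3-manifolds*, arXiv:1111.4338.

[Mu] G. Muller, *Skein and cluster algebras of marked surfaces*, arXiv:1204.0020.

[MWYY] Y. Meng, B. Wu, T. Yang, Y. Yang, *On the Volume Conjectures for Dehn-filled 3-manifolds along fundamental shadow link complements with big volume*, arXiv:2611.08517.

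[NZ] W. Neumann, D. Zagier, *Volumes of hyperbolic three-manifolds*, Topology 24 (1985).

[O] T. Ohtsuki, *On the asymptotic expansion of the quantum SU(2) invariant at $q=\exp(4\pi\sqrt{-1}/N)$ for closed hyperbolic 3-manifolds obtained by integral surgery along the figure-eight knot*, Algebr. Geom. Topol. 18 (2018).

[PP] C. Petronio, J. Porti, *Negatively oriented ideal triangulations and a proof of Thurston's hyperbolic Dehn filling theorem*, Expo. Math. 18 (2000).

[PW] T. Pandey, K. H. Wong, *On the asymptotic expansion for the relative Reshetikhin–Turaev invariants of fundamental shadow link pairs*, arXiv:2105.08805.

[Ro] J. Roberts, *Skein theory and Turaev–Viro invariants*, Topology 34 (1995).

[Sh] C. Shen, *The Chen–Yang volume conjecture for long integral fillings of fundamental shadow links*, arXiv:2609.11839.

[So] T. Soma, *Hyperbolic, fibred links and fibre-concordances*, Math. Proc. Cambridge Philos. Soc. 96 (1984).

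[SS] G. Schrader, A. Shapiro, *On b-Whittaker functions*, preprint (2018).

[TaV] V. Tarasov, A. Varchenko, *Geometry of q-hypergeometric functions, quantum affine algebras and elliptic quantum groups*, Astérisque 246 (1997).

[Th] W. Thurston, *The geometry and topology of three-manifolds*, Princeton lecture notes.

[WY] K. H. Wong, T. Yang, *Relative Reshetikhin–Turaev invariants, hyperbolic cone metrics and discrete Fourier transforms I*, arXiv:2008.05045.

[WY2] K. H. Wong, T. Yang, *On the Volume Conjecture for hyperbolic Dehn-filled 3-manifolds along the figure-eight knot*, arXiv:2003.10053.
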